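# Almost Dense Orbits in Typical Nearly Integrable Twist Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quasi-ergodic hypothesis predicts that a typical nearly integrable system has a dense orbit. We prove it up to a set of small measure for four-dimensional twist maps of large finite smoothness. For a prevalent perturbation, and almost every small value of its size, a single orbit accumulates on all KAM tori of a fixed Diophantine class. The closure of this orbit has nearly full measure, and each of these tori is Lyapunov unstable. The proof is variational and connects infinitely many resonances in the same system.

## 1. Introduction

Fermi [13] argued that a typical perturbation of an integrable system with at least three degrees of freedom should have an orbit that is dense in an energy level. KAM theory later showed that invariant tori fill most of the phase space. These tori do not separate, so Fermi's question survived [17]. Since Arnold's example [1], most work has addressed a weaker one, namely whether the actions can drift by an amount independent of the size of the perturbation.

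Capiński, Gonzalez, Marco and Mireles James [6] gave a computer assisted proof of such drift for a generalized standard map, over an explicit interval of actions along one normally hyperbolic manifold. Drift along a cylinder is generic in the a priori unstable and a priori chaotic settings [9, 15]. For convex a priori stable systems, the results of [5, 7, 8, 19, 22] give drift for cusp-residual sets of perturbations, in the strongest cases through any finite family of prescribed open sets. These constructions use finitely many resonances for each system, and the resulting orbits need not come arbitrarily close to any KAM torus.

To accumulate on KAM tori, an orbit has to use resonances of unbounded order in one fixed system. This has been achieved for specially built perturbations [12, 20, 28]. The closest result to ours is due to Guardia and Kaloshin [16], who obtain orbits accumulating on the KAM tori for a non-generic class of perturbations in two and a half degrees of freedom. They ask whether this holds for prevalent perturbations.

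We answer that question for the symplectic maps $f_\varepsilon$ of $\mathbb T^2\times\mathbb R^2$, $\mathbb T=\mathbb R/\mathbb Z$, defined by
$$f_\varepsilon(x,-\partial_1S)=(x',\partial_2S),\qquad S(x,x')=\tfrac12|x'-x|^2+\varepsilon W(x,x'),\qquad W\in C^r(\mathbb T^4).$$
These maps descend to $\mathbb T^4$. When $W$ depends only on $x$, they are the generalized standard maps of [6]. Theorem 2 shows that for prevalent $W$ and almost every small $\varepsilon$, one orbit has a closure of nearly full measure in $\mathbb T^4$.

The difficulty is that infinitely many double resonances must be crossed, with no control on their shape. We construct no invariant cylinders. Instead we show that at each point of a resonant line, either the resonance is locally stable or the Aubry set has a hole. In the second case, minimizing with a topological constraint at the hole produces connecting orbits.

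The variational framework comes from Mather [23] and Bernard [3]. Our probabilistic estimates are quantitative relatives of arguments of Mañé [21], Bernard and Contreras [4], and Cheng and Yan [9]. Moving around a double resonance at fixed energy is an idea of Cheng [7].

Section 2 collects background. Section 3 states the main theorem and proves the criteria for connecting orbits. Section 4 verifies these criteria along resonant lines and completes the proof. The normal form and the probabilistic estimates are proved in the appendices.

## 2. Preliminaries

We write $\|t\|$ for the distance from $t\in\mathbb R$ to $\mathbb Z$.

### 2.1. KAM tori

For $2<\tau<3$, let $D_\gamma$ be the set of $\omega\in\mathbb R^2$ with $\|m\cdot\omega\|\ge\gamma|m|^{-\tau}$ for all $m\in\mathbb Z^2\setminus\{0\}$.

**Theorem 1** ([24, 25])**.** *Let $r$ be large, and fix $W$ and $\gamma>0$. For small $\varepsilon$ and each $\omega\in D_\gamma$ there is an invariant Lagrangian graph $\mathcal T_\omega$ on which $f_\varepsilon$ is conjugate to the translation by $\omega$. The union of these tori has measure $1-O(\gamma)-o(1)$ in $\mathbb T^4$ as $\varepsilon\to0$.*

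### 2.2. Weak KAM theory

A *step* is a pair $(x,x')\in\mathbb R^2\times\mathbb R^2$, modulo simultaneous integer translations. We identify steps with points of the phase space. Orbits are the critical sequences of $\sum S$.

For $c\in\mathbb R^2$, the action of a path $\mathbf x=(x_0,\dots,x_m)$ is
$$A_c(\mathbf x)=\sum_{j=0}^{m-1}\big[S(x_j,x_{j+1})-c\cdot(x_{j+1}-x_j)+\alpha(c)\big].$$
A measure on steps is *closed* if its two marginals on $\mathbb T^2$ agree. The number $\alpha(c)$ is chosen so that the least action of a closed probability measure is zero.

A *subsolution* is a periodic function $u$ for which the *defect* $A_c(\mathbf x)-u(x_m)+u(x_0)$ is nonnegative on all paths. Paths of zero defect are *calibrated*. A subsolution is a *backward* (*forward*) *solution* if every point is the end (start) of a half-infinite calibrated path.

We use the following standard facts [3, 10, 14, 27].

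**(W1)** The function $\alpha$ is convex and superlinear, and $\partial\alpha(c)$ is the set of rotation vectors of the minimizing measures. We put $\alpha_\rho(c)=\alpha(c)-c\cdot\rho$ and denote its set of minima by $F_\rho$. Subsolutions are equi-Lipschitz for bounded $c$, and limits of solutions are solutions.

**(W2)** Let $A_c^n(x,y)$ be the least action in $n$ steps between points of $\mathbb T^2$, and let $h_c=\liminf_n A_c^n$. Then $\min_{N\le n\le N'}A^n_c$ is uniformly close to $h_c$ for $N'\gg N\gg1$. The functions $h_c(x,\cdot)$ and $-h_c(\cdot,y)$ are backward and forward solutions.

**(W3)** The Aubry set $\tilde{\mathcal A}(c)$ consists of the steps that lie on closed paths of arbitrarily small action. It is a compact invariant graph over $\mathcal A(c)=\{x:h_c(x,x)=0\}$, calibrated by every subsolution. Its invariant measures are the minimizing measures.

**(W4)** The relation $h_c(x,y)+h_c(y,x)=0$ divides $\mathcal A(c)$ into compact invariant *static classes*. Two subsolutions differ by a constant on each of them. A half-infinite path of finite defect converges to one of them. If there are finitely many, with representatives $a_i$, then every backward solution is $\min_i[u(a_i)+h_c(a_i,\cdot)]$, and symmetrically for forward solutions. We call $h_c(a_i,\cdot)$ and $-h_c(\cdot,a_i)$ *elementary*.

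**(W5)** If there is one static class, the solutions $u^\pm$ are unique up to constants. When they are normalized to agree on $\mathcal A(c)$, the function $u^-(x)+A_c(x,x')-u^+(x')$ is nonnegative and vanishes exactly on $\tilde{\mathcal A}(c)$.

**(W6)** If there are finitely many static classes, and at least two, then
$$\mathcal N=\bigcup_{i,j}\{x:h_c(a_i,x)+h_c(x,a_j)=h_c(a_i,a_j)\}$$
is larger than $\mathcal A(c)$. Each additional point lies on a heteroclinic orbit between two static classes, calibrated by the corresponding elementary solutions.

These facts also hold on finite covers of $\mathbb T^2$, with the same $\alpha$ and the lifted Aubry set. The substitution $x_j\mapsto x_j+jm$, $m\in\mathbb Z^2$, identifies the problems for $c$ and $c+m$. For small $\varepsilon$, Aubry steps satisfy $|x'-x-c|<1/10$.

### 2.3. Two facts from geometry

On a Riemannian two-torus, a shortest closed curve in a primitive homology class is simple, and its length is the stable norm of that class [2].

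The intersection of a square with a sublevel set of a cubic polynomial has a bounded number of components. Within each component, any two points are joined by a curve of length at most a constant times the side of the square [26].

## 3. Main results

Fix a smooth function $\phi:\mathbb R^4\to[0,1]$ equal to $1$ on $[-1,1]^4$ and supported in $[-2,2]^4$. For dyadic $\lambda\le2^{-5}$ and $z\in\lambda\mathbb Z^4/\mathbb Z^4$, call $\phi_{\lambda,z}=\phi((\cdot-z)/\lambda)$ a *bump*. Put
$$W_\xi=\sum_{\lambda,z}\lambda^{r+1}\xi_{\lambda,z}\phi_{\lambda,z},$$
where the $\xi_{\lambda,z}$ are independent and uniform on $[-1,1]$. The law of $W_\xi$ has compact support in $C^r(\mathbb T^4)$.

**Theorem 2.** *There are $\tau\in(2,3)$ and $r_0$ with the following property. Let $r\ge r_0$ be an integer and let $W_0\in C^r(\mathbb T^4)$ be arbitrary. For almost every $\xi$, the perturbation $W=W_0+W_\xi$ satisfies the following.*

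*For every $\gamma>0$ there is $\varepsilon_0>0$ such that, for almost every $\varepsilon\in(0,\varepsilon_0)$, the map $f_\varepsilon$ has an orbit whose forward limit set contains $\mathcal T_\omega$ for every $\omega\in D_\gamma$.*

*In particular, this orbit has unbounded action, its closure in $\mathbb T^4$ has measure $1-O(\gamma)-o(1)$, and all these tori are Lyapunov unstable.*

**Remark.** Since $W_0$ is arbitrary, this is prevalence in the sense of [18]. The random term depends on both $x$ and $x'$. The theorem does not cover pure potentials, analytic perturbations or higher dimensions, and it does not give a dense orbit.

Throughout, $\delta>0$ is a small absolute constant and $\tau=2+\delta/2$. We take $r\ge1/\delta$ large and put $M=\lceil6r/\delta\rceil$.

For a backward solution $u^-$ of $c$ and a forward solution $u^+$ of $c'$, define on paths in $\mathbb R^2$
$$\Phi(\mathbf x)=u^-(x_0)+c\cdot x_0+\sum_j S(x_j,x_{j+1})-c'\cdot x_m-u^+(x_m).\tag{1}$$

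Randomness enters only through the next proposition, proved in Appendix B.

**Proposition 3.** *For almost every $\xi$, properties (P1) and (P2) hold for all small $\varepsilon$, and (P3) holds for almost every small $\varepsilon$.*

**(P1)** *Let $c\in\mathbb R^2$ and let $\lambda\le\varepsilon^{\delta/r}$ be dyadic. There are no points $z_1,\dots,z_M\in\mathbb T^2$ and closed measures $\nu_1,\dots,\nu_M$ on $\{|x'-x-c|\le10\}$, of mass at most $\lambda^{-r/\delta}$ and action at most $\varepsilon\lambda^{r+10}$, whose marginals satisfy*
$$\nu_i(B(z_i,\lambda))\ge1,\qquad \nu_j(B(z_i,10\lambda))=0\quad(j\ne i).$$

**(P2)** *For any $c,c'$ with $|c-c'|<1/10$ and any $u^\pm$, only countably many local minima of $\Phi$ lie outside $\tilde{\mathcal A}(c)\cup\tilde{\mathcal A}(c')$.*

**(P3)** *If $\rho$ is rational and $c\in\operatorname{int}F_\rho$, then $c$ has one static class.*

Multiplying probability measures by $\lambda^{-3}$ gives the following consequence of (P1).

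**(P1′)** There are no $M$ closed probability measures on $\{|x'-x-c|\le10\}$, of action at most $\varepsilon\lambda^{r+13}$, whose supports in $\mathbb T^2$ are pairwise $20\lambda$-separated.

In particular every $c$ has fewer than $M$ static classes. We assume (P1)–(P3) from now on.

### 3.1. Gates

**Definition 4.** A *gate* from $c$ to $c'$ is a nonempty bounded open set $G\subset(\mathbb R^2)^{m+1}$ such that $\min_{\partial G}\Phi>\min_{\overline G}\Phi$ for all solutions $u^\pm$.

By (W1) and compactness, this inequality holds with a uniform margin, and $G$ remains a gate for all pairs near $(c,c')$.

Write $c\sim c'$ if there are chains of gates in both directions. This is an equivalence relation on $\{c:c\sim c\}$, and its *classes* are open. Call $c$ *good* if some class is dense in a neighbourhood of $c$. The good set is open, and the associated class is locally constant on it.

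**Lemma 5.** *For any sequence $(c_i)$ in one class, there is an orbit whose $i$-th marked segment has length at least $i$ and empirical measure within $1/i$ of a $c_i$-minimizing measure.*

*Proof.* Insert intermediate terms so that there is a gate $G_i$ from $c_{i-1}$ to $c_i$. Take finitely many paths in the sets $\overline G_i$. Join them on $\mathbb T^2$ by connecting paths with lengths in $[N_i,N_i']$, starting and ending with connecting paths whose outer ends are fixed.

Give the $i$-th connecting path the cost $A_{c_i}$. Give each gate path the cost (1) without the terms $u^\pm$. Minimize the total cost.

By (W2), each gate path then minimizes a function arbitrarily close to some $\Phi$, provided $N_i'\gg N_i\gg1$. So it lies in $G_i$, no constraint is active, and the concatenation is an orbit. The connecting paths have action bounded independently of $N_i$, so their empirical measures are as required when $N_i$ is large. A diagonal limit gives the infinite orbit. ∎

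### 3.2. Several static classes

The next lemma is a version of a theorem of Bernard [3].

**Lemma 6.** *If $c$ has at least two static classes on some finite cover, then there is a gate from $c$ to $c$.*

*Proof.* We work on the cover, with barrier $h$. The barrier of $\mathbb T^2$ is the minimum of $h(a_i+g,\cdot)$ over the deck translations $g$. On the static class of $a_i$,
$$h(a_i+g,\cdot)-h(a_i,\cdot)=h(a_i+g,a_i)\ge0.$$
If this number vanishes, then $a_i$ and $a_i+g$ lie in one static class, because $g$ has finite order, and the two functions coincide. Hence near its static class each elementary solution agrees with one from $\mathbb T^2$. Long segments of the heteroclinics in (W6) are therefore local minima of finitely many functionals (1). By (P2), $\mathcal N\setminus\mathcal A(c)$ is countable.

Fix a heteroclinic $(x_n^*)$ from the static class of $a_i$ to that of $a_j$. Choose small neighbourhoods $U_i,U_j$ of these two sets and a small disc $U$ around $x_0^*$, all with boundaries disjoint from $\mathcal N$. Let $G$ consist of the paths $(x_{-m},\dots,x_m)$ with steps shorter than a large constant and
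$$x_0\in U,\qquad x_n\in U_i\ \ (n\le-m_0),\qquad x_n\in U_j\ \ (n\ge m_0).$$
Here $U$ is lifted to $\mathbb R^2$, and $m_0$ is fixed so that the heteroclinic belongs to $G$.

Up to a constant, $\Phi=u^-(x_{-m})+A_c-u^+(x_m)$. As $m\to\infty$, its value on the heteroclinic tends to
$$u^-(a_i)+h(a_i,a_j)-u^+(a_j),$$
uniformly in $u^\pm$. A minimizer in $\overline G$ has bounded defect, so its two long end pieces pass $o(1)$-close to the two static classes.

Cut the minimizer at these two times. Its three parts realize $u^-(a_i)$, $h(a_i,a_j)$ and $-u^+(a_j)$ up to $o(1)$, where we take the nearby Aubry points as representatives. By (W4), all its points are $o(1)$-close to $\mathcal N$. Hence it is not on $\partial G$ when $m$ is large. ∎

**Corollary 7.** *Let $k\in\mathbb Z^2\setminus\{0\}$ and $l\in\mathbb Z$. If $\alpha(c+tk)=\alpha(c)+tl$ for $|t|\le t_0$, where $t_0>0$, then there is a gate from $c$ to $c$.*

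*Proof.* A path of $n$ steps from $x$ to $x+g$, $g\in\mathbb Z^2$, has action at least $t_0|k\cdot g-nl|$. After an integer translation of $c$ we may assume $|l|>|k|$. Then $H=\{g:k\cdot g\in l\mathbb Z\}$ is a proper subgroup of finite index. Distinct lifts of an Aubry point to $\mathbb R^2/H$ lie in distinct static classes. ∎

### 3.3. Holes

A change of coordinates on $\mathbb T^2$ isotopic to the identity alters $c\cdot x$ by a periodic function. It therefore preserves Aubry sets and gates. Any such coordinate may be used in this subsection.

Let $\rho$ be rational with least denominator $q$. Put $\Lambda=\mathbb Z^2+\mathbb Z\rho$ and $F=F_\rho$. The *trace* of a path is the polygon through the points $y_j=x_j-j\rho$. A point $o$ is a *hole* for $c$ if the traces of the orbits in $\tilde{\mathcal A}(c)$ avoid $o+\Lambda$.

For $c\in\operatorname{int}F$, a closed path of small action has a closed trace in $\mathbb R^2$, so its action is the same for all $c\in F$. Thus the Aubry set is the same for all $c\in\operatorname{int}F$, and we denote it by $\mathcal A_0$. By Corollary 7, $\operatorname{int}F$ lies in one class.

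**Proposition 8.** *Suppose that $F$ has nonempty interior and $c_*\notin\operatorname{int}F$. Assume that:*

1. *$o$ is a hole for $c_*$;*
2. *the traces of the orbits in $\mathcal A_0$ lie in the interiors of a locally finite $\Lambda$-invariant family of disjoint closed discs that miss $o$;*
3. *the boundary of $\{\alpha_\rho\le\alpha_\rho(c_*)\}$ is not a straight segment near $c_*$.*

*Then $c_*$ is good.*

*Proof.* By Lemma 6 we may assume that $c_*$ has one static class. All vectors $c,c',c_i$ below are close to $c_*$, and "small" means tending to zero as they tend to $c_*$. Normalize all their solutions to be close to the solutions $u_*^\pm$ of (W5). The difference $u^--u^+$ is small on $\mathcal A(c)$, because $h_c(x,\cdot)+h_c(\cdot,x)$ attains its minimum at $x$ when $x\in\mathcal A(c)$.

**Step 0: confinement.** Fix a bounded open neighbourhood $\mathcal U$ of $\tilde{\mathcal A}(c_*)$ such that traces of steps in $\overline{\mathcal U}$ avoid $o+\Lambda$. Call a concatenation $\mathbf x'\mathbf x''$ *tight* if
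$$u^-(x_0)+A_c(\mathbf x')+A_{c'}(\mathbf x'')-u^+(x_m)\le\kappa.\tag{2}$$
Here $\kappa>0$ is fixed so that all steps of a tight path lie in a compact subset of $\mathcal U$. This is possible by (W5), since the costs before and after any given step are bounded below by $u_*^-$ and $-u_*^+$, up to a small error. Subpaths of $\mathbf x'$ and $\mathbf x''$ have bounded action.

Take a ball $B(c^\circ,2r_1)\subset F$ and put $n=c_*-c^\circ$. Actions for vectors in this ball are bounded below. So a path of $m$ steps with $A_c$ bounded above satisfies
$$n\cdot(y_m-y_0)\ge r_1|y_m-y_0|+m\big(\alpha_\rho(c)-\min\alpha_\rho\big)-\mathrm{const}.\tag{3}$$

Join the points of $o+\Lambda$ into a grid. Say that $y$ is *beyond* an edge $J$ if $n\cdot y>\max_J n\cdot(\cdot)+R$, and define *before* symmetrically. By (3) we can fix $R$ so that a tight path starting beyond $J$ never meets $J$.

If $c\notin F$, a calibrated orbit goes to infinity in the direction of increasing $n\cdot y$. It crosses algebraically once any staircase of edges that follows a line $n\cdot y=\mathrm{const}$ ahead of it. So it has nonzero intersection number with some edge of the staircase. On paths with steps in $\mathcal U$ and ends off an edge, the intersection number with that edge is locally constant.

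**Step 1: gates within a level.** *If $c,c'\notin F$ satisfy $\alpha_\rho(c)=\alpha_\rho(c')>\alpha_\rho(\frac{c+c'}2)$, then there is a gate from $c$ to $c'$.*

Choose an edge $J$ with nonzero intersection number with an orbit in $\tilde{\mathcal A}(c)$. After a translation, $J$ is one of finitely many fixed edges. Adding a constant to (1), write
$$\Phi=u^-(x_{\rm first})+c\cdot y_{\rm first}+\sum\big(S+\alpha_\rho(c')\big)-c'\cdot y_{\rm last}-u^+(x_{\rm last}).\tag{4}$$
For a path cut where its trace meets $J$, this differs from the left side of (2) by a small amount. Truncating a path does not increase (4), and extending it by calibrated pieces leaves (4) unchanged.

Let $G_0$ be the set of paths $(x_{-m},\dots,x_m)$ with steps in $\mathcal U$, ends off $J$, nonzero intersection number with $J$, and $|y_0|<R_1$. Choose $R_1$ so that the last condition holds whenever $J$ is met at a time in $[0,q]$. Then take $m$ large.

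Follow the Aubry orbit until it is beyond $J$, continue with a $u^+$-calibrated orbit, and shift time by a multiple of $q$. This gives a path in $G_0$ with small $\Phi$. So every minimizer in $\overline G_0$ is tight, and by (3) it starts before $J$ and ends beyond $J$.

The only constraint that can be active is $|y_0|=R_1$. In that case, extend the path by calibrated orbits, shift time by a multiple of $q$, and truncate. The result is a minimizer inside $G_0$.

The Aubry sets of $c$ and $c'$ are disjoint, since a common minimizing measure would make $\alpha$ affine on $[c,c']$. Minimizers in $G_0$ extend to orbits joining these two sets, so by (P2) there are only countably many.

For each pair of elementary solutions, choose a small ball in $G_0$ around one minimizer. Choose the radii so that the boundaries contain no minimizer of any elementary pair. By (W4), the union of these balls is a gate.

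**Step 2: the complement of $F$.** By assumption 3, choose $c_1,c_2$ on the boundary of $\{\alpha_\rho\le\alpha_\rho(c_*)\}$, on opposite sides of $c_*$, with midpoint in the interior. For nearby levels $a>\min\alpha_\rho$, let $c_i(a)$ be the point of level $a$ on the ray from $c^\circ$ through $c_i$.

Step 1 gives $c_1(a)\sim c_2(a)$. It also relates every point of the arc between them to one of the endpoints, except for the corner when the arc consists of two segments. Classes are open, so the class of $c_1(a)$ does not depend on $a$. Thus one class is dense near $c_*$ outside $F$. This finishes the proof if $c_*\notin F$.

**Step 3: crossing $\partial F$.** Now $c_*,c_1,c_2\in\partial F$. If $c_1$ has several static classes, Lemma 6 joins $\operatorname{int}F$ to the class of Step 2. So assume it has one.

Fix $c_0\in\operatorname{int}F$ near $c_*$. We construct a gate from $c_0$ to every $c'\notin F$ sufficiently close to $c_1$. Reversing time gives a gate in the opposite direction, which completes the proof.

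Let $u_0^\pm$ and $u_1^\pm$ be the solutions for $c_0$ and $c_1$. The former are unique by (P3). Fix a disc $\Delta$ from assumption 2 with $\mathcal K=\Delta\cap\mathcal A_0\ne\emptyset$. By (W5), $\mathcal K$ has a neighbourhood $U_0\subset\Delta$ from which backward $u_0^-$-calibrated orbits stay near $\mathcal A_0$. Their traces stay in $\Delta$.

Since $\frac{c_1+c_2}2\in\operatorname{int}F$, a path with both $A_{c_1}$ and $A_{c_2}$ bounded has $|y_m-y_0|\le R'$ for some $R'$.

Take $c_2'\notin F$ extremely close to $c_2$, and a forward calibrated orbit for $c_2'$ starting in $\mathcal K$. It has nonzero intersection number with an edge $J$ at distance more than $R'+1$ from $\Delta$. By (3), this distance can be kept bounded as $c_2'\to c_2$.

Let $\mathcal P$ be the set of paths of any length that start in $U_0$, have steps in $\mathcal U$, have nonzero intersection number with $J$, and end beyond $J$. Consider (4) on $\mathcal P$ for the pair $(c_0,c_1)$. Up to a constant and a small error, it is the left side of (2) for the pair $(c_2,c_1)$, with the cut at $J$. That expression is small on the orbit just chosen, stopped when it is first beyond $J$. So minimizing sequences in $\mathcal P$ are tight.

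Let $Z$ be the set of limits in $U_0$ of initial points of minimizing sequences. *We claim that $Z\setminus\mathcal K$ is countable.* Extend the paths of such a sequence by $u_1^+$-calibrated orbits, and let $(x_j)_{j\ge0}$ be a limit with $x_0\in Z\setminus\mathcal K$. There are two cases.

*The trace is unbounded.* By (3), the approximating paths never return to $J$ after a fixed time $m$. Hence $(x_0,\dots,x_m)$ minimizes $\Phi$ in $\mathcal P$ and is a local minimum. It reaches $J$ with bounded $A_{c_2}$, so by the choice of $R'$ it lies in neither Aubry set. Thus (P2) applies.

*The trace is bounded.* Then the path has finite defect for $c_0$ and converges to $\mathcal A_0$. From some large time $m$ on, its trace stays in one disc $\Delta'$. We show that $(x_0,\dots,x_m)$ is a local minimum of (1) for $(u_0^-,u_0^+)$, so that (P2) applies again.

Suppose a nearby path were better by $\beta>0$. Continue it by a $u_0^+$-calibrated orbit. Since $\mathcal A_0$ is a single static class, we can then join it to $x_N$, for some large $N$, with defect less than $\beta/2$ and staying near $\mathcal A_0$. The trace of the continuation stays in $\Delta'$. Its endpoint is congruent to $y_N$ modulo $\Lambda$, and so equals $y_N$. The numbers of steps therefore agree modulo $q$.

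Substitute this path for the first $N$ steps of the minimizing sequence. The intersection number with $J$ is unchanged, because $\Delta'$ misses $o+\Lambda$. The limit of $\Phi$ decreases by at least $\beta/2$, a contradiction. This proves the claim.

Choose a neighbourhood $U$ of $\mathcal K$ with $\overline U\subset U_0$ and $\partial U\cap Z=\emptyset$. Backward calibrated extension by a multiple of $q$ steps shows that paths starting in $U$ approach $\inf_{\mathcal P}\Phi$. Paths starting on $\partial U$ stay a positive amount above it.

This strict inequality persists for all $c'\notin F$ close enough to $c_1$, whose forward solutions tend to $u_1^+$. For the upper bound, use a fixed path and extend it by a calibrated orbit. For the lower bound, truncate a competing path when it is first beyond $J$. Its displacement is then bounded, and $\alpha_\rho(c')\ge\alpha_\rho(c_1)$.

Fix such a $c'$ and a large length $m$. Minimizers are tight, and by (3) they end far beyond $J$. So the paths in $\mathcal P$ of length $m$ that start in $U$ form a gate. ∎

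## 4. Application to the resonant web

Let $\mathcal L=\{\rho:k\cdot\rho=l\}$, with $(k,l)\in\mathbb Z^3$ primitive and $k\ne0$. Put $\mathcal R=\bigcup_{\rho\in\mathcal L}F_\rho$. Each line $c+\mathbb Rk$ meets $\mathcal R$ in a compact interval $I$, the set of minima of $t\mapsto\alpha(c+tk)-tl$. These intervals vary upper semicontinuously, and each $F_\rho$ with $\rho\in\mathcal L$ is a union of them.

For $K\ge1$ set
$$\mu=\varepsilon K^{-r},\qquad X=\mu^{-\delta},\qquad Y=X^{1/r}=K^\delta\varepsilon^{-\delta/r}.$$
Call $\rho'\in\mathcal L$ *admissible* if, for some $K$,
$$|k|\le KY,\qquad \|m\cdot\rho'\|\ge\tfrac\gamma2|m|^{-3}\quad(0<|m|<K).$$

**Proposition 9.** *For small $\varepsilon$, the following holds for all lines and all admissible $\rho'$. Each interval $I\subset F_{\rho'}$ either meets the interior of $\mathcal R$ or consists of good points.*

We write $a\preceq b$ for $a\le X^Cb$. **Exponents denoted by $C$ are absolute**, and $\delta$ is chosen after all of them. Note that $K\le X$. Multiplicative constants may depend on $r$, $\delta$, $\gamma$ and $W_0$. They are smaller than $Y$ when $\varepsilon$ is small.

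### 4.1. The slow system

Apply Dirichlet's theorem, with bound $\mu^{-3/8}$, to one coordinate on $\mathcal L$. This gives a rational $\rho\in\mathcal L$, with least denominator $q$, such that
$$q\preceq\mu^{-3/8},\qquad q|\rho-\rho'|\preceq\mu^{3/8}.$$
It satisfies the same Diophantine inequalities as $\rho'$, with $\gamma/4$ in place of $\gamma/2$. With $\sigma=\sqrt\mu+|\rho-\rho'|$ we have
$$q\sigma\preceq\mu^{1/8},\qquad q\sigma^2\preceq\mu^{5/8},\qquad q\sigma^3\preceq\mu^{9/8}.\tag{5}$$

Appendix A gives a coordinate $\theta$, $C^1$-close to $x$, with the following property. Write $v=\theta'-\theta-\rho$. Up to a constant, a term $g(\theta')-g(\theta)$ and a term $c_\rho\cdot v$, the generating function is
$$U(\theta)+\beta(\theta)\cdot v+\tfrac12A(\theta)v\cdot v+O(|v|^3).\tag{6}$$
Here $\|U\|_{C^s}\preceq\mu K^s$ for $s\le r$, and $|\beta|\preceq\mu$. The matrix $A$ is $C^1$-close to the identity, with $\|A-\mathrm{Id}\|_{C^{r-2}}\preceq\varepsilon$. For all $v$, the function (6) lies between $\frac14|v|^2-X^C\mu$ and $|v|^2+X^C\mu$.

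Let $\bar U$ be the average of $U$ over $\Lambda/\mathbb Z^2$, and put $V=(\bar U-\min\bar U)/\mu$. The same average of $A^{-1}$ has no nonzero harmonics below order $K$. So it is within $X^C\mu$ of a constant matrix $\bar A^{-1}$. We measure velocities with $\bar A$.

Write $c=c_\rho+\sqrt\mu\,b$. Up to a coboundary, the action of a step is (6) plus $-\sqrt\mu\,b\cdot v-\min\bar U+\mu E(b)$, where $\mu E(b)=\alpha_\rho(c)+\mathrm{const}$. The global bounds on (6) give
$$\tfrac14|b|^2-X^C\le E(b)\le|b|^2+X^C.$$
By convexity, $\sqrt\mu|b|\preceq\sigma$ on $F_{\rho'}$. We only consider $b$ in this range.

Define
$$L(y,\dot y)=\tfrac12|\dot y|^2+V(y)-b\cdot\dot y+E(b),\qquad\eta_0=\mu^{1/9}.$$
Each step is given the duration $\sqrt\mu$. Actions and subsolutions are called *normalized* when divided by $\sqrt\mu$.

**Lemma 10.**

1. *Take a closed path of sufficiently small action, with length divisible by $q$. Between any two vertices of the polygon through the points $y_{iq}$, the normalized action is at least $\int(L-\eta_0)\,dt$. The steps of the trace are shorter than $\eta_0$.*
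2. *A curve of speed $\preceq\sigma/\sqrt\mu$ is followed within distance $\eta_0$ by the trace of a path with the same ends. This path has length divisible by $q$ and normalized action at most $\int(L+\eta_0)\,dt+\eta_0$.*

*Proof.* Straight paths show that any subsolution satisfies $u(y')-u(y)\preceq\sigma(|y'-y|+q\sigma)$. With the lower bound on (6), this gives $\sum|v_j|^2\preceq q\sigma^2$ on any almost calibrated block of $q$ steps.

On a block with this bound, the trace moves by $\preceq q\sigma$. Replace $\theta_j$ in (6) by $y+j\rho$, where $y$ is any point of the block's polygon. Then drop $\beta$ and the cubic term. By (5), the mean error per step is $\preceq\mu^{9/8}$.

For a given displacement $D=\sum v_j$, the least remaining kinetic energy is $\frac12D\cdot\big(\sum_jA(y+j\rho)^{-1}\big)^{-1}D$. Up to the same error, this is $\frac1{2q}\bar AD\cdot D$. The potential terms add up to $q\bar U(y)$. This proves part 1.

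For part 2, let the curve rest at its endpoint until a block is complete. By (5) this costs $\preceq\mu^{1/8}$. Then use the optimal $v_j$ on each block, together with Jensen's inequality. ∎

A curve is called *closed* if its displacement, which we call its *class*, lies in $\Lambda$. By part 2, repeating a closed curve produces a closed measure. Constant curves give $E\ge-\eta_0$.

For $4\eta_0\le\eta\le1$, put $w=V+E+\eta$. *Length* will refer to the metric $\sqrt{2w}\,|dy|$. The *cost* of a curve is
$$\mathcal C(\Gamma)=\operatorname{length}(\Gamma)-b\cdot(\text{displacement of }\Gamma).$$
It is the minimum of $\int(L+\eta)$ over all parametrizations. Hence, for a normalized subsolution $u$,
$$\mathcal C(\Gamma)\ge u(\text{end})-u(\text{start})-\eta.\tag{7}$$
For a closed curve, $\mathcal C(\Gamma)$ is at least $\eta-\eta_0$ times the duration of the optimal parametrization.

### 4.2. Shortening closed paths

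The error in Lemma 10 grows with time, while closed paths through an Aubry point can be arbitrarily long. The next lemma removes this difficulty. It is related to the Sard-type arguments of [11].

**Lemma 11.** *There is $\hat\eta\preceq\eta^{1/10}$ with the following properties.*

1. *The set $\partial\alpha(c)-\rho$ lies in the linear span of the classes of the closed curves of cost at most $\hat\eta$.*
2. *Each $\theta\in\mathcal A(c)$ is the initial point of a closed curve $\Gamma$ of cost at most $\hat\eta$ with $\min(w(\theta),1)\preceq\operatorname{diam}\Gamma+\eta$.*

*Proof.* For $y,y'\in\mathbb R^2$, put $D(y,y')=\inf\mathcal C-u(y')+u(y)$, the infimum being over curves from $y$ to $y'$. This satisfies the triangle inequality, and $D\ge-\eta$ by (7).

Take a closed path of sufficiently small action and repeat it a fixed number of times. Cut its polygon into arcs $[z_i,z_{i+1}]$ of equal duration in $[1,2]$, with the number of arcs divisible by $4$. By Lemma 10, on each arc $\int(L+\eta)$ exceeds the increment of $u$ by $O(\eta)$.

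Compare an arc of diameter $s\le1$ with its chord, using (7). This gives $\min w\le s\sqrt{2\max w}+O(\eta)$, with the extrema taken over the convex hull of the arc. Therefore
$$w(z_i)\preceq s+\eta.\tag{8}$$

Put $\nu=\eta^{2/5}$. We choose a finite set of *stations* $p\in\mathbb T^2$, with weights $e(p)\ge\eta$. To each arc we attach a lift $p_i$ of a station such that
$$D(z_{i-1},p_i)\preceq e(p_i),\qquad D(p_i,z_{i+2})\preceq e(p_i).\tag{9}$$

*Arcs of diameter at least $\nu$.* Such an arc meets a square grid of mesh $\nu/2$. Place stations along the grid with spacing $\sqrt\eta$, and give each the weight $\eta$. Let $\varphi$ be the piecewise linear variation of $[z_{i-1},z_{i+2}]$ that moves the meeting point to the nearest station.

The actions of the two curves varied by $\pm\varphi$ add up to at most twice the original action plus $X^C\eta$. Applying (7) to the curve varied by $-\varphi$ gives (9). These stations have total weight $\preceq\sqrt\eta/\nu=\eta^{1/10}$.

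*Arcs of diameter less than $\nu$.* Here $w(z_i)\preceq\nu$ by (8). Divide $\mathbb T^2$ into squares of side about $\nu^{1/4}$. On each square, $w$ is within $X^C\nu$ of a cubic polynomial. By Section 2.3, the relevant points $z_i$ are covered by $\preceq\nu^{-1/2}$ sets of diameter $\preceq\nu^{3/4}$ in our metric. Choose one station in each, with weight $\nu^{3/4}$. Then (9) holds, and the total weight is $\preceq\nu^{1/4}=\eta^{1/10}$.

The stations $p_i$ with $i\equiv2\pmod4$ form a closed walk. Decompose it into cycles that repeat no station. By (9), each cycle gives a closed curve of cost $\preceq\eta^{1/10}$, and their classes add up to the class of the polygon. Applying this to closed-up recurrent orbits of the ergodic minimizing measures proves part 1.

For part 2, take $z_0=\theta$. Keep the arc $[z_0,z_1]$, erase the loops of the walk from $p_2$ to $p_{-2}$, and use (8). ∎

**Corollary 12.** *If $E$ varies by less than $\eta/4$ on $b+[-t_0,t_0]k$, where $t_0>\hat\eta$, then $c\in\operatorname{int}\mathcal R$.*

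*Proof.* The hypothesis is open in $b$. Closed curves have nonnegative cost in our metric for both $b\pm t_0k$. So a closed curve of class $g$ has $\mathcal C\ge t_0|k\cdot g|$. Since $k\cdot\Lambda=\mathbb Z$, part 1 of Lemma 11 gives $\partial\alpha(c)\subset\mathcal L$. ∎

### 4.3. Proof of Proposition 9

Let $e$ generate $\Lambda\cap k^\perp$. The dual lattice of $\Lambda$ has covolume $q$ and no nonzero vector shorter than $K$. Hence $|e|=|k|/q\le\mathrm{const}\cdot Y/K$.

Let $b^0$ be the point on the line containing $I$ for which $\upsilon=\bar A^{-1}b^0$ is parallel to $e$. Let $C_*$ be a large absolute constant.

**Case 1: $K|e|\le Y^{-C_*}$ or $|\upsilon|\ge X^{C_*}$.**

Let $V_k(k\cdot y)$ be the average of $V$ along $e$. Under the first condition, $|V-V_k|\preceq(K|e|)^r\le X^{-C_*}$. Under the second, $V-V_k=\upsilon\cdot\nabla\chi$ with $|\nabla\chi|\preceq X^{-C_*}$, and $\int\dot y\cdot\nabla\chi=0$ on closed curves. In both cases, closed curves satisfy
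$$\int\big(\tfrac14|\dot y-\upsilon|^2+V-V_k+\eta_1\big)\,dt\ge0,\qquad\eta_1=X^{C-C_*}.\tag{10}$$
No exponent $C$ in Case 1 depends on $C_*$.

Straight curves of velocity $\upsilon$ give, for all $t$ in our range,
$$E(b^0+tk)\ge E_0-\eta_0,\qquad E_0=\tfrac12|\upsilon|^2-\min V_k.$$
Lemma 10 and (10) give $E(b^0)\le E_0+2\eta_1$.

The straight curves on $k\cdot y=i/M$, averaged over their starting points, produce $M$ closed probability measures. Their actions at $b^0$ are at most $\mu(V_k(i/M)-\min V_k+3\eta_1)$. Apply (P1′) with $\lambda$ comparable to $K^{-1}Y^{-2}$, for which $\varepsilon\lambda^{r+13}\succeq\mu$. For large $C_*$ we obtain $\max V_k-\min V_k\succeq1$.

So there are a periodic density $p\preceq1$ of mean one and a number $t_0\succeq1$ with $2t_0^2|k|^2p^2\le V_k-\min V_k$. On a closed curve,
$$\int k\cdot\dot y\,dt=\int p(k\cdot y)\,k\cdot(\dot y-\upsilon)\,dt.$$
For $|t|\le t_0$, the term $t\,k\cdot\dot y$ is therefore absorbed by $V_k-\min V_k$ and the remaining $\frac14|\dot y-\upsilon|^2$. Hence $E(b^0+tk)\le E_0+2\eta_1$. For large $C_*$, Corollary 12 applies with $\eta=16\eta_1$, and $I$ meets $\operatorname{int}\mathcal R$.

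**Case 2: neither condition holds.**

Now $q\preceq1$, and $|b|\preceq1$ on $I$. Nonzero vectors of $\Lambda$ have norm at least $\min(|e|,1/|k|)\ge K^{-1}Y^{-C_*}$. Put $\eta=4\eta_0$ and $t_1=\eta^{1/20}$.

*Step 1: the discs.* At $b=0$ we have $|E|\le\eta_0$. A constant curve at $y$ then gives a closed probability measure of action at most $\mu(V(y)+2\eta_0)$. So (P1′) yields the following for each $\lambda$ comparable to some $K^{-1}Y^{-C}$:

> There is $V_0\succeq1$ such that $\{V\le V_0\}$ is covered, modulo $\Lambda$, by $M$ balls of radius $30\lambda$.

In particular $\max V\succeq1$. Interpolating with $\|V\|_{C^r}\preceq K^r$ gives $|\nabla V|\le KY^C\max V$. So $V\ge\frac12\max V$ on a ball $B$ of radius $d=K^{-1}Y^{-C}$ that embeds in $\mathbb R^2/\Lambda$.

Apply the covering statement again, with $\lambda$ comparable to $d/Y$ and with $V_0<\frac12\max V$. Double the balls that meet $\{V\le V_0\}$, and repeatedly replace two intersecting discs by the smallest disc containing both. We obtain a $\Lambda$-invariant family of disjoint discs, with total radius much less than $d$ modulo $\Lambda$. They miss the concentric ball $\frac12B$.

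Outside the discs $w\succeq1$. So a closed curve of class $g$ has length $\succeq|g|$. By part 1 of Lemma 11, a neighbourhood of $b=0$ lies in $F_\rho$. By part 2, applied at $b=0$, we have $V<V_0$ on $\mathcal A_0$. Thus assumption 2 of Proposition 8 holds for every $o\in\frac12B$.

Assume now that $I$ does not meet $\operatorname{int}\mathcal R$, and fix $c\in I$. We show that $c$ has a hole in $\frac12B$.

*Step 2: cheap curves of class $\pm e$.* We have $E(b\pm t_1k)>E(b)+2\eta$ for both signs. Otherwise Corollary 12, with $16\eta$ in place of $\eta$, would apply at $b\pm t_1k/2$. Lemma 10, applied at $b\pm t_1k$, then gives closed curves $\Gamma^\pm$ of classes $g^\pm$ with
$$0\le\mathcal C(\Gamma^\pm)<t_1n^\pm,\qquad n^\pm=\pm k\cdot g^\pm.$$

Write $g^+/n^++g^-/n^-=se$, choosing the sign of $e$ so that $s\ge0$. The stable norm of $se$ is at most $s\,b\cdot e+2t_1$. The lower bound on lengths gives $s\,b\cdot e\succeq1$, so $s\succeq1$. By Section 2.3, there is a simple closed curve of class $e$ with cost $\preceq t_1$. Its lifts $\Gamma_j$, $j\in\mathbb Z$, are disjoint circles that separate the cylinder $\mathbb R^2/\mathbb Ze$.

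Closed curves have nonnegative cost. So we can subtract the increment of a $\Lambda$-periodic function and make the cost of every arc nonnegative. One period of $\Gamma^\pm$ passes through $n^\pm$ consecutive annuli between the circles. Therefore one can pass from any $\Gamma_j$ to either neighbour at cost at most $t_1$.

Let $\theta\in\mathcal A(c)\cap(\frac34B+\Lambda)$, and take the curve from part 2 of Lemma 11. Its diameter is $\succeq1$. If it is not closed in the cylinder, each of its periods meets the circles $\Gamma_j$. In that case keep the piece between the last meeting before $\theta$ and the first meeting after $\theta$. Its ends lie on equal or neighbouring circles. Close it up using these circles and at most one passage, and include one full turn around a circle.

In either case we obtain a closed curve in the cylinder through $\theta$, with cost $\preceq t_1$ and diameter $\succeq1$. Put it in general position and split it into simple loops. The contractible loops have total length $\preceq t_1$, since their cost equals their length.

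Let $\lambda$ now be dyadic and comparable to $Kd^2/Y^2$. The curve has length $\succeq1$ inside $B(\theta,\lambda/4)$. So a loop of class $\pm e$ and cost $\preceq t_1$ meets this ball.

*Step 3: the hole.* Suppose that no point of $\frac12B$ is a hole. Then every $o\in\frac12B$ is within $\eta_0$ of $\mathcal A(c)+\Lambda$. Step 2 gives a loop $\Gamma_o$ of class $\pm e$ and cost $\preceq t_1$ that passes within $\lambda/3$ of $o$.

Comparison with a straight loop shows that $\Gamma_o$ has length at most $\mathrm{const}\cdot|e|\sqrt{\max w}$. On $B$ we have $w\ge\frac12\max w$. So $\Gamma_o+\Lambda$ has Euclidean length $O(|e|)$ in $B$. Its $20\lambda$-neighbourhood covers a fraction $O(\lambda|e|/d^2)=O(1/Y)$ of $\frac12B$.

Choose $M$ independent points from a fine grid in $\frac12B$. With positive probability, these points $o_1,\dots,o_M$ satisfy
$$\operatorname{dist}(o_i,\Gamma_{o_j}+\Lambda)>20\lambda\qquad(i\ne j).$$

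Lemma 10 turns each loop into a closed measure. Per turn, its action is $\preceq\sqrt\mu\,t_1$ and its number of steps is $\preceq1/(\eta\sqrt\mu)$. The number of steps within $\lambda$ of $o_i$ is $\succeq1/\sqrt\mu$, because $q\preceq1$ and the speed is $\preceq1$.

Divide by this last number. We obtain measures of mass at most $\mu^{-1}\le\lambda^{-r/\delta}$ and action $\preceq\mu t_1$. Since $\varepsilon\lambda^{r+10}\succeq\mu$, this contradicts (P1) when $\delta$ is small.

*Step 4: conclusion.* Since $I$ misses $\operatorname{int}F_\rho$, the line containing $I$ supports $\{\alpha_\rho\le\alpha_\rho(c)\}$ at $c$. If the boundary of this set is straight near $c$, then it is parallel to $k$, and Corollary 7 applies. Otherwise Proposition 8 applies. In both cases $c$ is good. ∎

### 4.4. Proof of Theorem 2

Consider a segment of admissible points on a resonant line, and the intervals $I$ above it. By Corollary 7 and Proposition 9, the relative interior of each $I$ consists of good points. So each $I$ has an associated class.

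This class is locally constant. If $I$ meets $\operatorname{int}\mathcal R$, this follows from Corollary 7. Otherwise it follows from the upper semicontinuity of $I$ and the openness of the good set. The union of the sets $F_\rho$ over the segment is connected, so the whole segment has one class.

Two such segments that meet at $\rho$ have the same class. Indeed, a relative interior point of $F_\rho$ is relatively interior to its interval for both lines.

Fix $\omega\in D_\gamma$. For $K=1,2,4,\dots$ put $d_K=\frac\gamma4K^{-\tau-1}$, and define $N$ by $N^{-3}=d_K/100$. The unimodular lattice
$$\{(k/N,\;N^2(k\cdot\omega-l)):(k,l)\in\mathbb Z^3\}$$
has no nonzero vector shorter than $\mathrm{const}\cdot N^{-\delta/6}$. By Minkowski's second theorem, its covering radius is at most $R=\mathrm{const}\cdot N^{\delta/3}$.

Choose lattice points within $R$ of $(100R,0,0)$ and of $(0,100R,0)$. They give a nearly vertical and a nearly horizontal resonant line. Both pass within $d_K/100$ of $\omega$, and both have $|k|\le\mathrm{const}\cdot K^{1+\delta}\le KY$. Their parts in $B(\omega,d_K)$ are admissible. For $K=1$ the entire lines are admissible.

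A nearly horizontal segment of level $K$ meets the nearly vertical segments of levels $K$ and $2K$. At level $1$, every nearly horizontal line meets every nearly vertical line, even for different $\omega$. So all these segments, for all $\omega\in D_\gamma$, have one class $\mathcal G$. Its closure meets $F_\omega$ for every $\omega\in D_\gamma$.

An invariant Lagrangian graph is calibrated. So the invariant measure of $\mathcal T_\omega$ minimizes the action among measures with rotation vector $\omega$, and is $c$-minimizing for $c\in F_\omega$. The graph property gives $\tilde{\mathcal A}(c)=\mathcal T_\omega$. Hence this is the only $c$-minimizing measure, and its support is all of $\mathcal T_\omega$.

Apply Lemma 5 to a sequence dense in $\mathcal G$. For every $\omega\in D_\gamma$, the empirical measures of suitable segments of the resulting orbit converge to the invariant measure of $\mathcal T_\omega$. So the limit set of this orbit contains $\mathcal T_\omega$. Theorem 1 gives the remaining assertions. ∎

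## Appendix A. The normal form

We stop Kolmogorov's iteration at order $K$. Write the generating function as $\frac12|v|^2+P(\theta,v)$, up to a constant, a coboundary and a term linear in $v$. Initially $P=\varepsilon W(\theta,\theta+\rho+v)$, considered for $|v|\le2$.

Put $U=P(\cdot,0)$, $\beta=\partial_vP(\cdot,0)$ and $A=\mathrm{Id}+\partial_v^2P(\cdot,0)$. Let $\Pi_N$ be Fourier truncation to $|m|<N$, where $N\le K$. Solve
$$g(\theta+\rho)-g(\theta)=\Pi_NU-\langle U\rangle,$$
$$\psi(\theta+\rho)-\psi(\theta)=\Pi_N\big[A^{-1}\big(\nabla g(\theta+\rho)+\zeta-\beta\big)\big],$$
where the constant vector $\zeta$ makes the mean of the right side vanish. Substitute $\theta+\psi(\theta)$ for $\theta$, and subtract $g(\theta')-g(\theta)+\zeta\cdot v+\langle U\rangle$. This cancels $U$ and $\beta$ up to truncation errors and quadratic terms.

Set $\epsilon=\|U\|_{C^0}+\|\beta\|_{C^0}$ and $H=\|P\|_{C^r}$. The divisors are at least $\mathrm{const}\cdot N^{-3}$. For $N$ above a constant $N_*$, the interpolation and composition inequalities give
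$$\epsilon'\le N^C\epsilon^2+N^{C-r}H,\qquad H'\le N^CH,\qquad \|P'\|_{C^3}\le\|P\|_{C^3}+N^C\epsilon.$$
Also $\|\psi\|_{C^4}\le N^C\epsilon$, and the domain in $v$ shrinks by at most a comparable amount.

If $K\le N_*$, there is nothing to do. Otherwise use cutoffs $N_{j+1}=N_j^{3/2}$ that start in $[N_*,N_*^{3/2}]$ and end at $K$. For large $r$ and small $\varepsilon$, induction gives
$$H_j\le\mathrm{const}\cdot\varepsilon N_j^{2C},\qquad\epsilon_{j+1}\le\mathrm{const}\cdot\varepsilon N_j^{3C-r}.$$
The corrections are summable in low norms, with sum $O(\varepsilon)$.

At the end, $H\preceq\varepsilon$ and $\epsilon\preceq\mu$. Interpolation gives the bounds stated after (6). For $|v|\ge1$, the total change of coordinates gives $P=O(\varepsilon|v|)$, which yields the global bounds.

## Appendix B. Proof of Proposition 3

By integer translation we may assume that $c\in[0,1]^2$.

**Proof of (P1).** Fix $\lambda$, and suppose that (P1) fails for some $c$ and some $\varepsilon\ge\lambda^{r/\delta}$. Then there are bumps $\phi_1,\dots,\phi_M$ of scale $\lambda$ with
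$$\int\phi_i\,d\nu_i\ge\mathrm{const}\cdot\lambda^2,\qquad\int\phi_i\,d\nu_j=0\quad(j\ne i).$$
Round $(\varepsilon,c,\alpha(c))$ to a grid of mesh $\lambda^{4r/\delta}$. This changes the action of each $\nu_i$ by less than $\varepsilon\lambda^{r+10}$.

Fix the rounded data, the bumps, and all other coefficients of $W_\xi$. Suppose that failure occurs for two coefficient vectors $\xi,\xi'\in[-1,1]^M$. The measure $\nu_i$ obtained for $\xi$ is closed, so its action for $\xi'$ is nonnegative. Hence $\xi_i-\xi_i'\le O(\lambda^7)$. By symmetry, the set of such vectors has diameter $O(\lambda^7)$.

Summing over the data and the bumps, the probability of failure at scale $\lambda$ is
$$O\big(\lambda^{-16r/\delta-4M+7M}\big)=O(\lambda).$$
By the Borel–Cantelli lemma, almost surely failure occurs at only finitely many scales. These scales are excluded when $\varepsilon$ is small.

**Proof of (P2).** Suppose that (P1) holds and (P2) fails. Then $\Phi$ has uncountably many non-Aubry minimizers in the interior of a closed box $Q$ with rational vertices. Each extends by calibrated tails to an orbit asymptotic to $\tilde{\mathcal A}(c)$ and $\tilde{\mathcal A}(c')$.

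Choose $M'+1$ distinct such orbits $\mathbf x^0,\dots,\mathbf x^{M'}$, where $M'>(r+15)(6M+7)$. Their tails have steps within $1/5$ of $c$, so they remain distinct and non-Aubry on $\mathbb T^4$. For $i\ge1$, choose a bump $\phi_i$ equal to $1$ at a step of $\mathbf x^i$, whose support misses both Aubry sets and the other orbits.

There are only countably many choices of $Q$, of the bumps, and of a positive rational lower bound for $\varepsilon$. Fix these choices and all other coefficients. It remains to show that the exceptional vectors in $[-1,1]^{M'}$ form a null set.

Let $\lambda$ be small and put $T=\lambda^{-r-14}$. Consider the pieces of our orbits over the times $[-2T,-T]$. They avoid the chosen bumps. Closing each piece with one extra step gives a closed probability measure of action $O(1/T)$. By (P1′), a maximal $20\lambda$-separated family of these pieces has fewer than $M$ members. Call their initial points *entries*. Define *exits* in the same way from the forward tails.

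The *data* are $\varepsilon,c,c',\alpha(c),\alpha(c')$, the entries and exits, and the values there of $u^-$ and $u^+$, normalized by $u^\pm(0)=0$. Round them to mesh $\lambda/T$. There are $O(\lambda^{-(r+15)(6M+7)})$ possibilities.

Consider paths with uniformly bounded steps that go from an entry to a path in $Q$, and from there to an exit. Require each of the two connections to have at most $4T$ steps. Assign the cost (1), with $u^-(x_0)$ replaced by the value at the entry plus the action of the first connection, and symmetrically at the exit. Let $\Psi(\xi)$ be the infimum of this cost, computed with the rounded data.

The subsolution inequalities give $\Psi(\xi)\ge\min_Q\Phi-O(\lambda)$. Each $\mathbf x^i$ gives a path of cost $\min_Q\Phi+O(\lambda)$: start along a selected piece, jump to $\mathbf x^i$ where the two are $20\lambda$-close, and do the same at the other end. For $i=0$, this path meets none of the chosen bumps. For $i\ge1$, it meets only $\phi_i$, with total weight at least one.

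Let $\xi,\xi'$ be exceptional vectors with the same rounded data. The paths of index $0$ give $|\Psi(\xi)-\Psi(\xi')|=O(\lambda)$. The paths of index $i$ then give $|\xi_i-\xi_i'|=O(\lambda)$. So for all sufficiently small $\lambda$, each exceptional vector lies in a set of measure
$$O\big(\lambda^{M'-(r+15)(6M+7)}\big),$$
and this set does not depend on the vector. Letting $\lambda\to0$ proves (P2).

**Proof of (P3).** Fix $\varepsilon$ and a rational $\rho$. The least value of $\int S$ over closed probability measures with rotation vector $\rho$ is concave in each coefficient. So it is almost surely differentiable in each coefficient. All minimizers then give the same integral to every bump, and no two of them have disjoint supports.

For $c\in\operatorname{int}F_\rho$, every static class carries such a minimizer, so there is only one static class. Fubini's theorem gives (P3) for almost every $\xi$ and almost every $\varepsilon$. ∎
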